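\documentclass[11pt,letterpaper]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem*{example}{Example (Selling Impressions)}

\newcommand{\opt}{\textsc{Opt}}
\newcommand{\alg}{\textsc{Alg}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}

\title{Online Stochastic Matching, Simulated Arrivals,\\ and the Surplus of an Offline Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In online stochastic matching, $n$ vertices drawn i.i.d.\ from a known distribution arrive one by one, and each must be matched at once to a free offline neighbor or be discarded.
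Huang and Shu (2021) gave polynomial-time algorithms with competitive ratios $0.711$ for unweighted matching and $0.7009$ for vertex-weighted matching.
We give one short proof of both results, with the larger ratio $\frac{e}{e+1} > 0.731$, valid for every $n$.
The algorithm simulates the remaining arrivals and follows an optimal matching of the simulated graph.

The analysis is an induction on the number of remaining arrivals.
It rests on one inequality about the number of spare neighbors of an offline vertex, which we prove by revealing the arrivals in a suitable order.
It needs no linear program, no differential equation, and no numerical verification.
\end{abstract}

\section{Introduction}

Online bipartite matching goes back to Karp, Vazirani, and Vazirani~\cite{KVV}, and much of the later interest in it comes from advertising.

\begin{example}
A website has a list of advertisers, each willing to buy one impression from certain kinds of visitors.
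Every visit must be sold on the spot.
Past traffic tells the website how common each kind of visitor is, but not who comes next.
\end{example}

Here the advertisers are the \emph{offline vertices} of a bipartite graph and the visitors are its \emph{online vertices}.
The problem is \emph{unweighted} if all advertisers pay the same price, and \emph{vertex-weighted} if each has its own.
An algorithm is judged by its \emph{competitive ratio}, the fraction of the optimum in hindsight that it guarantees in expectation.

\paragraph{Worst Case and Random Order Models.}
Against an adversary, the best ratio is $1-\frac1e$ with or without vertex weights~\cite{KVV,AGKM}.
Shuffling the arrivals makes $0.696$ achievable in the unweighted case~\cite{MY}.

\paragraph{Online Stochastic Matching.}
Feldman, Mehta, Mirrokni, and Muthukrishnan~\cite{FMMM} proposed drawing the online vertices i.i.d.\ from a known distribution.
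For general distributions, the unweighted ratio was raised to $0.702$ by Manshadi, Oveis Gharan, and Saberi~\cite{MOS} and to $0.706$ by Jaillet and Lu~\cite{JL}.
Huang and Shu~\cite{HS} then obtained $0.711$, and $0.7009$ with vertex weights.
Their ratios hold under Poisson arrivals, and up to a factor $1-O(n^{-1/2})$ for exactly $n$ arrivals.
The proofs combine a linear program (LP) of exponential size, a converse of Jensen's inequality, a separate amortization for each objective, and numerical estimates.

Two later results also pass $0.711$.
Huang, Shu, and Yan~\cite{HSY} reached $0.716$ for both objectives, using online correlated selection, the second level of an LP hierarchy, and a converse Jensen inequality for that level.
Their simpler Top Half Sampling algorithm gives $0.706$.
D\"utting, Feldman, and Molina~\cite{DFM} recently proved that the optimal unweighted ratio under Poisson arrivals is $1-e^{1-e} \approx 0.8206$, which meets the upper bound of Chierichetti et al.~\cite{CGPV}.
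Their underlying guarantee holds for each offline vertex separately, and so is not confined to unit weights.
They establish an exact duality with a scheduling problem through an Euler-characteristic identity, and then analyze a posterior scheduling policy.
They also give a short argument for exchangeable instances.
Their general algorithm does not run in polynomial time.

\subsection{Our Contributions}

We reprove the two competitive ratios of Huang and Shu, by a different algorithm and in a stronger form.

\begin{theorem}
\label{thm:main}
Unweighted and vertex-weighted online stochastic matching admit a polynomial-time algorithm that is $\frac{e}{e+1}$-competitive for every distribution and every number of arrivals.
Under Poisson arrivals, the ratio $(1-\varepsilon)\frac{e}{e+1}$ is achievable for any $0<\varepsilon<1$, in time polynomial also in $1/\varepsilon$.
\end{theorem}

The ratio is below the optimal one of~\cite{DFM}; our aim is a short proof.
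Still, it is the best ratio that we know of for a polynomial-time algorithm.
The only fact about matchings that we import is that a non-maximum matching has an augmenting path.

\begin{table}[ht]
\centering
\caption{Competitive ratios for general arrival rates. The first three rows are for Poisson arrivals or $n \to \infty$.}
\medskip
\begin{tabular}{lccc}
\toprule
& Unweighted & Vertex-weighted & Polynomial time \\
\midrule
Huang and Shu~\cite{HS} & $0.711$ & $0.7009$ & yes \\
Huang, Shu, and Yan~\cite{HSY} & $0.716$ & $0.716$ & yes \\
D\"utting, Feldman, and Molina~\cite{DFM} & $0.8206$ & see above & no \\
\textbf{This paper} & $\mathbf{0.731}$ & $\mathbf{0.731}$ & \textbf{yes} \\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Conceptual Contribution: The Remaining Optimum as Potential.}
Let $V$ be the expected optimum of the remaining instance when $k$ arrivals are left.
Following a simulated optimum earns $V/k$ from the next arrival.
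Meanwhile $V$ drops for two reasons: an online vertex is gone, and an offline vertex may be gone too.
Each loss is at most $V/k$, which gives the ratio $\frac12$.
We show that the two losses together are at most $(1+\frac1e)V/k$, which gives $\frac{e}{e+1}$.

\paragraph{Technical Contribution: Surplus.}
The \emph{surplus} of an offline vertex counts the neighbors that a maximum matching of the rest of the graph can spare.
Losing the vertex hurts exactly when its surplus is at least one.
If its surplus is at least two, however, losing its online partner costs nothing.
Section~\ref{sec:surplus} shows that the probabilities of these two events differ by at most $\frac1e$.

\subsection{Other Related Work}

Deciding by solving a sampled future is an old heuristic~\cite{VB}, and we claim novelty only for the analysis.
Statistics of the offline optimum guide the algorithms in~\cite{MOS,TWW}.
Treating the current arrival as a random one of $k$ exchangeable vertices is a device of Kesselheim et al.~\cite{KRTV}, and Gupta et al.~\cite{GGPW} re-solve on the free vertices in stochastic metric matching.
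Huang, Shu, and Yan~\cite{HSY} and Huang et al.~\cite{HLLS} also track the whole matching instead of single vertices, but through an LP solution.

Lemmas~\ref{lem:offline} and~\ref{lem:online} are elementary pieces of Dulmage--Mendelsohn theory~\cite{DM}, and the splitting into weight levels in Section~\ref{sec:weighted} is standard.
The proof of Lemma~\ref{lem:search} trades a count of arrivals for a length.
This is akin to the duality of~\cite{DFM}, though we use none of their results.

For integral arrival rates, Brubach et al.~\cite{BSSX} obtained $0.7299$, which Theorem~\ref{thm:main} also exceeds.

\section{The Two Arrival Models}
\label{sec:model}

Let $J = \{1, \dots, |J|\}$ be the offline vertices, numbered so that their weights satisfy $w_1 \ge \dots \ge w_{|J|} \ge 0$.
In the unweighted case all weights are $1$.
Let $I$ be a finite set of online types, where type $i$ has a neighborhood in $J$ and a probability $p_i$.

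\paragraph{Online Stochastic Matching.}
Exactly $n$ online vertices arrive, with types drawn independently from $(p_i)_{i \in I}$.
The algorithm knows $n$ and the distribution.
It irrevocably matches each arrival to a free neighbor or discards it.
We write $\alg$ for the expected weight of the offline vertices that it matches, and $\opt$ for the expected maximum weight in the realized graph.
It is \emph{$\Gamma$-competitive} if $\alg \ge \Gamma \cdot \opt$ on every instance.

\paragraph{Poisson Arrival Model.}
Here the vertices of each type $i$ arrive by an independent Poisson process of rate $\Lambda p_i$ during the time interval $[0,1]$.
The next lemma lets us ignore this model in the rest of the paper.

\begin{lemma}
\label{lem:poisson}
An algorithm that is $\Gamma$-competitive in online stochastic matching, run with $n = \lceil \Lambda/\varepsilon \rceil$, yields a $(1-\varepsilon)\Gamma$-competitive algorithm in the Poisson arrival model.
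\end{lemma}

\begin{proof}
Cut $[0,1]$ into $n$ equal slots.
Give the algorithm the first arrival of each slot, or an isolated vertex if the slot is empty, and discard all other arrivals.
The algorithm then faces $n$ i.i.d.\ vertices from a known distribution.
Let $\opt'$ be the expected optimum of this instance.

Let $f(m)$ be the expected optimum with $m$ vertices drawn from $(p_i)$, so that $\opt = \E f(N)$ for a Poisson variable $N$ of mean $\Lambda$.
Given $N = m$ and the types, the arrival times are independent and uniform, so each vertex is discarded with probability at most $\frac{m-1}{n}$.
Deleting a random one of $m$ vertices shows that $(m-1) f(m) \le m f(m-1)$.
Therefore
\[
    \opt - \opt' \le \frac1n \, \E\big[(N-1) f(N)\big] \le \frac1n \, \E\big[N f(N-1)\big] = \frac{\Lambda}{n} \, \opt \le \varepsilon \cdot \opt ~. \qedhere
\]
\end{proof}

\section{Surplus of an Offline Vertex}
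\label{sec:surplus}

For a set $S \subseteq J$ and a collection $T$ of online vertices, let $\nu(S,T)$ be the size of a maximum matching between $S$ and $T$.
Let $T_k$ be a list of $k$ independent draws from $(p_i)$, and put
\[
    V_k(S) = \E \, \nu(S, T_k) ~.
\]

Call a set of vertices on one side of a bipartite graph \emph{matchable} if some matching covers it.
We use the transversal matroid property~\cite{EF}:
\begin{quote}
$(\ast)$ If $X$ lies on one side, then every inclusion-maximal matchable subset of $X$ is a largest one.
\end{quote}
It holds because augmenting a matching between $X$ and the other side never uncovers a vertex.

Fix $S$ for the rest of this section.

\begin{definition}[Surplus]
For $j \in S$, split $T$ into the neighbors $A$ of $j$ and the non-neighbors $B$.
The \emph{surplus} of $j$ is
\[
    d_j(T) = |A| + \nu(S-j, B) - \nu(S-j, T) ~.
\]
\end{definition}

\subsection{Deleting a Vertex}

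\begin{lemma}
\label{lem:offline}
For any $j \in S$, we have $\nu(S,T) - \nu(S-j,T) = \one\{d_j(T) \ge 1\}$.
\end{lemma}

\begin{proof}
The left side is $0$ or $1$.
In the graph without $j$, use $(\ast)$ to extend a largest matchable subset of $B$ to a largest matchable subset of $T$.
This gives a maximum matching that covers $\nu(S-j,T) - \nu(S-j,B)$ vertices of $A$, and so misses exactly $d_j(T)$ of them.
If $d_j(T) \ge 1$, we can add an edge to $j$.
If $d_j(T) = 0$, then $\nu(S,T) \le |A| + \nu(S-j,B) = \nu(S-j,T)$.
\end{proof}

\begin{lemma}
\label{lem:online}
For any $k \ge 1$,
\[
    k \big( V_k(S) - V_{k-1}(S) \big) \le V_k(S) - \sum_{j \in S} \Pr\big[ d_j(T_k) \ge 2 \big] ~.
\]
\end{lemma}

\begin{proof}
Fix $T$ and a maximum matching $M$ between $S$ and $T$.
Deleting an online vertex lowers $\nu(S,T)$ by at most $1$, and not at all if $M$ misses that vertex.

Suppose that $d_j(T) \ge 2$.
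By Lemma~\ref{lem:offline}, $M$ matches $j$ to some $t$.
Deleting $t$ shrinks $A$ by one, keeps $B$, and does not increase $\nu(S-j,T)$, so $d_j(T-t) \ge 1$.
Lemma~\ref{lem:offline} now gives
\[
    \nu(S,T-t) = \nu(S-j,T-t) + 1 \ge (|M|-1) + 1 = \nu(S,T) ~.
\]
Thus deleting $t$ costs nothing either.
Distinct $j$ have distinct partners, and hence
\[
    \sum_{t \in T} \big( \nu(S,T) - \nu(S,T-t) \big) \le \nu(S,T) - \big| \{ j \in S : d_j(T) \ge 2 \} \big| ~.
\]
Take expectations with $T = T_k$.
\end{proof}

\subsection{From One Spare Neighbor to Two}

\begin{lemma}
\label{lem:search}
For any $j \in S$ and $k \ge 1$,
\[
    \Pr\big[ d_j(T_{k-1}) \ge 1 \big] \le \Pr\big[ d_j(T_k) \ge 2 \big] + \frac1e ~.
\]
\end{lemma}

\begin{proof}
The left side is $0$ if $k=1$, so let $k \ge 2$.
Partition $[0,1)$ into intervals, one of length $p_i$ for each type $i$.
Generate each online vertex as an independent uniform point, whose interval determines its type.

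We look for the points by the following search, which is not told how many there are.
It takes the types in a fixed order and scans each interval from left to right, possibly with interruptions.
\begin{enumerate}[label=\emph{Phase \arabic*.}, leftmargin=5em, itemsep=2pt]
    \item Scan the intervals of all types that are not adjacent to $j$.
    \item Let $X$ be the set of vertices found so far.
    Take the first type that is not fully scanned and of which one more vertex would increase $\nu(S-j,X)$.
    Scan its interval until a point is found or the interval ends.
    Repeat while such a type exists.
    \item Scan everything that remains.
\end{enumerate}

\noindent\textbf{(Step 1: Phase 3 finds exactly $d_j(T)$ points.)}
Phase 1 finds $B$, and each point found in Phase 2 raises $\nu(S-j,X)$ by one.
When Phase 2 ends, no single hidden point would raise it further.
So in the graph without $j$, a largest matchable subset of $X$ is maximal in $T$, and $(\ast)$ gives $\nu(S-j,X) = \nu(S-j,T)$.
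Hence Phase 2 finds $\nu(S-j,T) - \nu(S-j,B)$ points of $A$, and leaves $d_j(T)$ points to Phase 3.

\medskip
\noindent\textbf{(Step 2: The final gap.)}
Run the search on $T_{k-1}$, and let $G$ be the length that is still unscanned when the last point is found.
We claim that
\begin{equation}
\label{eqn:gap}
    \Pr[G > g] = (1-g)^{k-1} \qquad \text{for } 0 \le g \le 1 ~.
\end{equation}
Condition on the history at the start or just after a find, and suppose that $\ell \ge 1$ points are hidden in an unscanned set of length $u$.
These points are independent and uniform in that set, and the order of scanning is determined until the next find.
So the unscanned length at the next find is distributed as the maximum of $\ell$ independent uniform numbers in $[0,u]$, whatever the search rule.
Therefore $G$ has the same law as under a plain left-to-right sweep of $[0,1)$, for which~\eqref{eqn:gap} is clear.

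\medskip
\noindent\textbf{(Step 3: One more point.)}
Let $T_k = (t_1, \dots, t_k)$.
For $1 \le a \le k$, let $E_a$ be the event that $d_j(T_k - t_a) \ge 1$ and that $t_a$ lies in the set still unscanned when the search on $T_k - t_a$ finds its last point.
Since $t_a$ is uniform and independent of the other points,
\[
    \Pr[E_a] = \E\big[ G \cdot \one\{ d_j(T_{k-1}) \ge 1 \} \big] ~.
\]
On $E_a$, the searches on $T_k$ and on $T_k - t_a$ agree up to that last find, which is in Phase 3 by Step~1.
So the search on $T_k$ finds $t_a$ last, and finds at least two points in Phase 3.
Thus the events $E_1, \dots, E_k$ are disjoint, and each implies $d_j(T_k) \ge 2$.
We conclude that
\[
    \Pr\big[ d_j(T_{k-1}) \ge 1 \big] - \Pr\big[ d_j(T_k) \ge 2 \big]
    \le \E\big[ (1 - kG) \cdot \one\{ d_j(T_{k-1}) \ge 1 \} \big]
    \le \E \max\{1 - kG, 0\} ~.
\]
By~\eqref{eqn:gap}, the right side equals
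\[
    \int_0^1 \Pr[kG \le y] \, dy = 1 - \int_0^1 \Big( 1 - \frac{y}{k} \Big)^{k-1} dy = \Big( 1 - \frac1k \Big)^k \le \frac1e ~. \qedhere
\]
\end{proof}

\section{The Algorithm}

For a set $U \subseteq J$ and a list $T$ of online vertices, define a matching $M(U,T)$ as follows.
Go through $U$ from the heaviest vertex to the lightest, in the order of their numbers.
Keep a vertex whenever the kept set stays matchable into $T$.
Then match the kept set by a fixed deterministic rule.
This takes one augmenting path search per offline vertex.

\begin{algorithm}[Simulate and Match]
\label{alg:main}
When an online vertex arrives, let $U$ be the set of free offline vertices, and let $k$ be the number of arrivals left, counting this one.
\begin{enumerate}[itemsep=0pt, topsep=3pt]
    \item Draw $k-1$ fresh independent vertices from $(p_i)$.
    \item Insert the real vertex among them at a uniformly random position, forming a list $T$.
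    \item Match the real vertex to its partner in $M(U,T)$, or discard it if it has none.
\end{enumerate}
\end{algorithm}

The running time is polynomial.
Call $J_h = \{1, \dots, h\}$ a \emph{prefix} of the offline vertices.

\begin{lemma}
\label{lem:marginals}
Condition on the history before an arrival, and let $S = U \cap J_h$ for any prefix $J_h$.
The arrival is matched to each $j \in S$ with probability $x_j/k$, for some numbers $0 \le x_j \le 1$ with $\sum_{j \in S} x_j = V_k(S)$.
\end{lemma}

\begin{proof}
Let $x_j$ be the probability that $M(U,T)$ covers $j$.
The list $T$ is distributed as $T_k$, and the position of the real vertex is uniform and independent of $T$.
So the real vertex is the partner of $j$ with probability $x_j/k$.
The kept vertices of $S$ form a maximal matchable subset of $S$, so by $(\ast)$ there are $\nu(S,T)$ of them.
Taking expectations gives $\sum_{j \in S} x_j = V_k(S)$.
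\end{proof}

\section{Unweighted Matching}

Let $\Gamma = \frac{e}{e+1}$.
The next theorem counts matched vertices in any prefix.
The case $J_h = J$ says that Algorithm~\ref{alg:main} is $\Gamma$-competitive for unweighted matching.

\begin{theorem}
\label{thm:prefix}
For any prefix $J_h$, Algorithm~\ref{alg:main} matches at least $\Gamma \cdot V_n(J_h)$ vertices of $J_h$ in expectation.
\end{theorem}

\begin{proof}
We show the following by induction on $k$.
From any state with $k$ arrivals left and free set $U$, the algorithm matches at least $\Gamma \cdot V_k(S)$ vertices of $S = U \cap J_h$ in expectation.
This is trivial for $k = 0$.

Let $k \ge 1$, take $x_j$ from Lemma~\ref{lem:marginals}, and write $V = V_k(S) = \sum_{j \in S} x_j$ and $r_j = \Pr[d_j(T_k) \ge 2]$.
By Lemma~\ref{lem:online},
\[
    V_{k-1}(S) \ge V - \frac1k \Big( V - \sum_{j \in S} r_j \Big) ~.
\]
By Lemmas~\ref{lem:offline} and~\ref{lem:search}, removing $j$ from $S$ lowers $V_{k-1}(S)$ by at most $r_j + \frac1e$.
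Let $S'$ be the part of $S$ that is still free after the next arrival.
Since $x_j \le 1$,
\[
    \E \, V_{k-1}(S') \ge V_{k-1}(S) - \sum_{j \in S} \frac{x_j}{k} \Big( r_j + \frac1e \Big) \ge V_{k-1}(S) - \frac1k \Big( \sum_{j \in S} r_j + \frac{V}{e} \Big) ~.
\]
When we combine the two bounds, the terms $r_j$ cancel and leave $\E \, V_{k-1}(S') \ge V - (1+\frac1e) \frac{V}{k}$.

The next arrival matches a vertex of $S$ with probability $V/k$.
By the induction hypothesis and $\Gamma (1+\frac1e) = 1$, the expected total is at least
\[
    \frac{V}{k} + \Gamma \Big( V - \Big(1+\frac1e\Big) \frac{V}{k} \Big) = \Gamma \cdot V ~. \qedhere
\]
\end{proof}

\section{Vertex-weighted Matching}
\label{sec:weighted}

The weights require no further idea, because Theorem~\ref{thm:prefix} holds for all prefixes at once.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $w_{|J|+1} = 0$.
Any set $Y \subseteq J$ has weight $\sum_{h=1}^{|J|} (w_h - w_{h+1}) \, |Y \cap J_h|$, where the coefficients are nonnegative.
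No matching of the realized graph covers more than $\nu(J_h, T_n)$ vertices of $J_h$.
Hence Theorem~\ref{thm:prefix} gives
\[
    \alg \ge \Gamma \sum_{h=1}^{|J|} (w_h - w_{h+1}) \, V_n(J_h) \ge \Gamma \cdot \opt ~.
\]
The statement for Poisson arrivals follows from Lemma~\ref{lem:poisson}.
For instance, $\varepsilon = 10^{-3}$ gives a ratio above $0.73$.
\end{proof}

\end{document}
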